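\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\ia}{\mathsf{a}}
\newcommand{\ib}{\mathsf{b}}
\newcommand{\ix}{\mathsf{x}}

\title{No property A for two-dimensional cellular automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the group of reversible cellular automata on $\Z^2$, over any alphabet with at least two symbols, is not exact. That is, it has a finitely generated subgroup without Yu's property A. Such a subgroup cannot be assembled from amenable, linear and hyperbolic groups by extensions, amalgams and directed unions. The same conclusion follows for full shifts over every group containing $\Z^2$. The proof uses no small cancellation theory. We give a criterion for non-exactness in terms of tree-like Schreier graphs, and realize these graphs by machine heads that follow the Hilbert curve.
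\end{abstract}

\section{Introduction}

In \cite{Yu00} Guoliang Yu introduced a weak form of amenability called \emph{property A}. We use the following formulation \cite{HR00}. A group $H$ with a finite generating set $S$ has property A if for every $\varepsilon>0$ there are a finite set $E\subset H$ and probability measures $\xi_h$ supported on $Eh$ such that
\[ \|\xi_{sh}-\xi_h\|_1\le\varepsilon\qquad (h\in H,\ s\in S). \]
Each of the following is equivalent to property A:
\begin{itemize}
\item $H$ has an amenable action on a compact space \cite{HR00}.
\item The reduced C*-algebra of $H$ is exact \cite{GK02,Oz00}.
\end{itemize}
Accordingly, a countable group is called \emph{exact} if all its finitely generated subgroups have property A. Amenable groups, hyperbolic groups \cite{Yu00} and linear groups \cite{GHW05} are exact. The class is closed under subgroups, extensions, directed unions, amalgamated products and HNN extensions, see \cite{Wi06}.

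For a finite alphabet $\Sigma$ and a countable group $G$, write $\Aut(\Sigma^G)$ for the group of shift-commuting homeomorphisms of the full shift $\Sigma^G$. Its elements are the \emph{reversible cellular automata}. A central problem is to understand the finitely generated subgroups of these groups, see \cite{BLR88,KR90,Ho10} and, more recently, \cite{Sa18,CS24,Sa25}.

Salo \cite{Sa17} proved that $\Aut(\Sigma^\Z)$ fails the Tits alternative. His counterexample is elementary amenable, and the subgroups known before it were built from finite groups by graph products and finite extensions. He therefore suggested that a weaker structure theorem might hold. Exactness is a generous test for this. It would follow from any description of the finitely generated subgroups in terms of free, linear and amenable pieces and the operations listed above.

\begin{question}
Is $\Aut(\Sigma^{\Z^d})$ exact?
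\end{question}

We show that the answer is negative for all $d\ge2$.

The first non-exact groups are due to Gromov \cite{Gr03}. Osajda \cite{Os20,Os18} gave further examples, including residually finite ones. These groups are defined by graphical small cancellation presentations, which provide no action by local rules. We start from an action instead. As in the work of Gromov and Osajda, the obstruction to property A comes from randomly labelled finite graphs. The consequence of property A that we contradict is a form of the uniform local amenability of \cite{BNSWW13}.

The cellular automata are built from Kari's plane-filling tiles \cite{Ka94} and a theorem of Aubrun and Sablik \cite{AS14}. Making a machine reversible by recording its history goes back to Landauer and Bennett \cite{Be73}. Keeping heads apart with arrows is familiar from simulations of Turing machines by cellular automata \cite{BKS16}.

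\section{Results and corollaries}

\begin{theorem}
\label{thm:main}
Let $\Sigma$ be a finite alphabet with $|\Sigma|\ge2$, and let $G$ be a countable group containing $\Z^2$. Then $\Aut(\Sigma^G)$ has a finitely generated subgroup without property A.
\end{theorem}

The facts recalled in the introduction give the following.

\begin{corollary}
Let $d\ge2$ and $|\Sigma|\ge2$. The reduced C*-algebra of $\Aut(\Sigma^{\Z^d})$ is not exact, and the group has no amenable action on a compact space. It has a finitely generated subgroup which cannot be obtained from amenable, linear and hyperbolic groups by taking subgroups, extensions, directed unions, amalgamated products and HNN extensions.
\end{corollary}

Section~\ref{sec:trees} states a criterion for non-exactness, which is proved in Sections~\ref{sec:colour} and~\ref{sec:large}. Section~\ref{sec:plane} constructs cellular automata satisfying the criterion, and Section~\ref{sec:embed} passes to arbitrary $\Sigma$ and $G$.

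The second dimension is used to enforce an aperiodic hierarchy by local rules. We do not settle the one-dimensional case.

\begin{question}
Is $\Aut(\Sigma^\Z)$ exact?
\end{question}

\section{Trees with gates}
\label{sec:trees}

Put $q=1000$ and $j=(7q)^{100}$, and let
\[ F=B_0*B_1*A_1*\dots*A_j, \]
where every factor is cyclic of order $q$. A \emph{letter} is a nontrivial element of a factor. We speak of $A$-letters and $B$-letters, and the letters in $A_c$ have \emph{colour} $c$. Words are applied from left to right, so the word $s_1\dots s_k$ represents $s_k\cdots s_1\in F$.

A \emph{forest} is a set $Z$ with partial maps $z\mapsto z_s$, one for each letter $s$, such that
\begin{itemize}
\item the point $z_s$ determines $z$ and $s$,
\item whether $z_s$ is defined depends only on $z$ and the factor containing $s$,
\item $(z_s)_{s'}$ is undefined if $s$ and $s'$ belong to the same factor.
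\end{itemize}
We call $z_s$ a \emph{child} of $z$. A \emph{descending path} is a sequence of points, each a child of the previous one. For a factor $\Gamma$, the sets $\{z_s : s\in\Gamma\}$, where $z$ has $\Gamma$-children and $z_1=z$, are pairwise disjoint. Let $\Gamma$ act on them by $s'\cdot z_s=z_{s's}$, and fix all other points. This defines an action of $F$ on $Z$.

Let $r_{-1}=0$ and $r_0=1$. Integers $r_m\ge r_{m-1}+2$, for $m\ge1$, will be chosen later. Put $n_m=4^{r_m-r_{m-1}}/2$. Define words in the \emph{instructions} $\ib_0,\ib_1,\ia,\ix_1,\ix_2,\dots$ by letting $W_{-1}$ be empty, $W_0=\ib_0\ib_1\ib_0$, and
\[ W_m=(W_{m-1}\ia)^{n_m-1}\,W_{m-1}\;\ix_m\;W_{m-1}\,(\ia W_{m-1})^{n_m-1}. \]
Thus $W_m$ is a palindrome of length $4^{r_m}-1$, and a prefix of $W_{m+1}$.

To each suffix $W$ of one of these words we recursively attach a finite forest $T(W)$ with a root $o$. For $m\ge1$ we write
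\[ R_m=T(W_{m-2}). \]
\begin{itemize}
\item For the empty word, $T(W)$ is a single point.
\item The root of $T(\ib_iW)$ has a child for each letter of $B_i$, and the root of $T(\ia W)$ has a child for each $A$-letter. Each child is the root of a copy of $T(W)$.
\item The root of $T(\ix_mW)$ has a child for each $A$-letter $s$. This child is the root of a copy of $R_m$. In addition it has a child for each $A$-letter whose colour differs from that of $s$, and each of these is the root of a copy of $T(W)$.
\end{itemize}
Note that all $A$-letters fix the root of $T(W_m)$.

A point of a forest is an \emph{$m$-gate} if, together with its $B$-children and all their descendants, it forms a copy of $R_m$. A descending path \emph{passes} the gate if it arrives there by an $A$-letter and leaves by an $A$-letter.

\begin{theorem}
\label{thm:criterion}
There is a computable sequence $(r_m)$ with the following property. Suppose that $Z$ is a forest such that
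\begin{enumerate}
\item[(a)] for every $m$, some orbit in $Z$ is a copy of $T(W_m)$,
\item[(b)] for every $m\ge1$, every sufficiently long descending path passes an $m$-gate.
\end{enumerate}
Then the image $H$ of $F$ in $\mathrm{Sym}(Z)$ does not have property A.
\end{theorem}

The gates of one level cut out finite subgraphs of the Cayley graph of $H$. Property A would give subsets of bounded size with small boundary in these subgraphs. We show that, inside any set with small boundary, one can nevertheless get through the gates of all lower levels, which forces the set to be large.

\section{Random colourings}
\label{sec:colour}

Let $Z$ and $H$ be as in Theorem~\ref{thm:criterion}. By (a), $H$ acts on every $T(W_m)$. Fix $N\ge0$ and put $R=T(W_N)=R_{N+2}$. The \emph{token} of a group element $h$ is $h^{-1}o\in R$, and its \emph{$m$-slot} is $h^{-1}o\in R_m$.

A \emph{colouring} is a map $\tau:R\to\{1,\dots,j\}$. It gives each group element the colour of its token. The group acts on colourings by $h\tau=\tau\circ h^{-1}$. A \emph{move} $h\to sh$ is \emph{open} if $s$ is a $B$-letter, or an $A$-letter having the colour of $h$. An $A$-move changes neither the token nor any slot. In particular the reverse of an open move is open.

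Call $\tau$ \emph{bad} if there are $m\ge1$, $n\ge8|R_m|$, a word of length at most $40n$ with at most $n/8$ $A$-letters, and $n$ marked prefixes of this word with distinct tokens, such that:
\begin{quote}
two marked prefixes have the same colour whenever they have the same $m$-slot and no $A$-move is made at that slot between them.
\end{quote}

\begin{lemma}
\label{lem:bad}
The proportion of bad colourings is at most $10^{-8}$.
\end{lemma}

\begin{proof}
Fix $m$ and $n$. Choosing the colours of the $A$-letters last, we count at most $(7q)^{40n}j^{n/8}$ marked words. For each of them, the condition splits the $n$ distinct tokens into at most $|R_m|+n/8\le n/4$ classes, each of which must be monochromatic. For a uniformly random colouring this has probability at most $j^{-3n/4}$. Since $m\le|R_m|\le n$, the proportion is at most $\sum_{n\ge1}n\big((7q)^{40}j^{-5/8}\big)^n<10^{-8}$.
\end{proof}

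\begin{lemma}
\label{lem:finite}
For every colouring $\tau$, the set $\Theta\subset H$ of elements reachable from the identity by open moves is finite.
\end{lemma}

\begin{proof}
The word of an open path has no subword $sws'$ in which $s,s'$ are $A$-letters of different colours and $w$ fixes the root of $R$. Indeed, the moves $s$ and $s'$ would be made at the same token. We claim that words without such subwords move the points of $Z$ by a uniformly bounded distance.

The parent relation on $Z$ has no cycles, since by (b) a cycle would contain gates of all levels. So each orbit is a tree under this relation. Suppose that a word takes $z$ to a distant point $z'$. The tree geodesic between them contains a long descending path, which passes an $(N+2)$-gate $y$. Inverting the word if necessary, we may assume that $z'$ is a descendant of $y$ through an $A$-child, and that $z$ lies outside the set $Y$ consisting of $y$ and its descendants.

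The last time the moving point enters $Y$, it arrives at $y$ by an $A$-letter $s$. It stays in the copy of $R$ at $y$ until an $A$-letter $s'$ is applied at $y$. The colours of $s$ and $s'$ differ, as otherwise the point would leave $Y$ again. This gives a forbidden subword and proves the claim.

Join each colouring $\sigma$ to $s\sigma$ whenever $s$ is a $B$-letter or has colour $\sigma(o)$. Open paths from the identity correspond to paths from $\tau$ in this finite graph. Hence $K=\{h\in\Theta : h\tau=\tau\}$ is a finitely generated group, and the fibres of $h\mapsto h\tau$ on $\Theta$ are cosets of $K$. By the claim, the $K$-orbits in $Z$ have bounded size. A finitely generated group acting faithfully with orbits of bounded size is finite.
\end{proof}

Given $\tau$, call a nonempty finite set $C\subset H$ \emph{almost closed} if $h\tau$ is bad for no $h\in C$, and at most $|C|/q$ open moves lead from $C$ to its complement.

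\begin{lemma}
\label{lem:small}
If $H$ has property A, there is $M$ such that for every $N$, some colouring admits an almost closed set of size at most $M$.
\end{lemma}

\begin{proof}
Take $E$ and $\xi$ for $\varepsilon=10^{-8}$, and put $M=|E|$. Choose $\tau$ in a component of the graph of colourings in which the proportion of bad ones is at most $\varepsilon$. The fibres of $h\mapsto h\tau$ on $\Theta$ have equal size, so $h\tau$ is bad for at most $\varepsilon|\Theta|$ elements $h\in\Theta$. Let $\Theta'$ consist of the others. The sets
\[ C(g,\theta)=\{h\in\Theta' : \xi_h(g)>\theta\} \]
have size at most $M$. Sum over $g\in H$ and integrate over $\theta>0$. The sizes of these sets contribute $|\Theta'|\ge|\Theta|/2$. There are fewer than $3q$ open moves at each element, so the open moves leaving these sets contribute at most $3q|\Theta|(\varepsilon+\varepsilon)<|\Theta|/(2q)$. Hence one of the sets is almost closed.
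\end{proof}

\section{Almost closed sets are large}
\label{sec:large}

Theorem~\ref{thm:criterion} follows from Lemma~\ref{lem:small} and the next statement.

\begin{proposition}
\label{prop:large}
There is a computable choice of $(r_m)$ such that, for every $N$ and every colouring of $T(W_N)$, every almost closed set has at least $2^N$ elements.
\end{proposition}

Fix an almost closed set $C$. All paths in this section are open and stay in $C$. A \emph{clique} is a class of elements of $C$ connected by open $A$-moves. It has one colour and at most $q$ elements. The first and last points of a path $\rho$ are written $\rho^-$ and $\rho^+$.

\subsection{Runs and their cost}

An \emph{$m$-crossing} is a path $u_0,u_1,\dots,u_k,u_{k+1}$ such that the first and last moves are $A$-moves of different colours, $u_1$ and $u_k$ have the same $m$-slot, and no other $A$-move of the path is made at that slot. Its reverse is again an $m$-crossing. Its word carries the root of $T(\ix_mW)$ to a gate, around the attached copy of $R_m$, and on to the root of a copy of $T(W)$.

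Give the instructions weights
\[ \omega(\ib_i)=1,\qquad \omega(\ia)=400,\qquad \omega(\ix_m)=400\ell_m,\quad\text{where } \ell_m=2\omega(W_{m-1})+2, \]
and $\omega$ is extended additively to words. A \emph{crossing system} of level $m$ is a set $X_m$ of $m$-crossings of length at most $\ell_m$, closed under reversal, such that at most one of them starts in any given clique.

Suppose that $X_1,\dots,X_m$ are given, where $m\le N$. A \emph{run} of a word of instructions is a sequence of consecutive \emph{steps}: a $B_i$-move for $\ib_i$, an $A$-move for $\ia$, and a member of $X_i$ for $\ix_i$. We have
\begin{equation}
\label{eq:distinct}
\text{distinct runs of $W_m$ with the same last point start at distinct tokens.}
\end{equation}
Indeed, let $g$ be the element represented by a run $\rho$. The point $go\in T(W_N)$ records the letter of every ordinary step, and the first and last letters of every crossing. A member of $X_i$ is determined by its last point, so $go$ and $\rho^+$ determine $\rho$. The token of $\rho^-$ is $(\rho^+)^{-1}go$, which proves \eqref{eq:distinct}.

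Write $W_m=w_1\dots w_L$. Let $\mu$ be a finite measure on the runs of $W_m$, with total mass $|\mu|$, and let $\mu^+(v)$ be the mass of the runs ending at $v$. For $0\le k\le L$ put
\[ M_k(\mu)=\sum_\sigma\max\{\mu(\rho) : \rho\text{ ends with }\sigma\}, \]
where $\sigma$ ranges over the runs of $w_{k+1}\dots w_L$ (over the points of $C$ if $k=L$), and an empty maximum is zero. These numbers are non-increasing in $k$. Put
\[ \Lambda_m=2^{m+10}\big(\omega(W_m)+400+|R_{m+1}|\big) \]
and define
\begin{equation}
\label{eq:cost}
\cost(\mu)=\sum_{k<L}\omega(w_{k+1})M_k(\mu)+\Lambda_mM_L(\mu)+32\sum_{Q}\max_{v\in Q}\mu^+(v),
\end{equation}
where $Q$ ranges over the cliques. The cost is monotone and homogeneous. It is Lipschitz for the $\ell^1$ norm, with constant $\omega(W_m)+\Lambda_m+32$. If $\chi:C\to[0,1]$ is constant on cliques, then
\begin{equation}
\label{eq:additive}
\cost\big(\chi(\rho^+)\mu\big)+\cost\big((1-\chi(\rho^+))\mu\big)=\cost(\mu).
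\end{equation}
Call $\mu$ \emph{symmetric} if it is invariant under reversal of runs. We prove the following by induction on $m\le N$:
\begin{quote}
$(*)_m$\quad There are crossing systems $X_1,\dots,X_m$ and a symmetric probability measure on the runs of $W_m$ of cost at most $4-2^{-m}$.
\end{quote}
This suffices. For the measure in $(*)_N$ we have $M_L\le4/\Lambda_N$, so at least $\Lambda_N/4\ge2^N$ runs end at some point. Their first points are distinct by \eqref{eq:distinct}.

For $m=0$, take the counting measure. At most $|C|/q$ open moves leave $C$, so its mass is at least $0.99|C|(q-1)^3$. For the same reason there are at most $2|C|/q$ cliques. Also $M_k\le|C|(q-1)^{3-k}$ and $\Lambda_0<5\cdot10^5$. So the cost is at most $1.1|C|(q-1)^3$, and normalizing gives $(*)_0$.

\subsection{An optimal measure}

Assume $(*)_m$, with $m<N$. Keeping $X_1,\dots,X_m$, let $\mu$ be a symmetric probability measure of least cost $\kappa\le4-2^{-m}$, and put $\pi=\mu^+$. Every symmetric measure then has cost at least $\kappa$ times its mass.

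Deleting all runs that start or end in a clique $Q$ removes mass at most $2\pi(Q)$ and cost at least $32\max_Q\pi$. Deleting those that start or end at a point $v$ removes mass at most $2\pi(v)$ and cost at least $\Lambda_m\max_{\rho^+=v}\mu(\rho)$. Therefore
\begin{equation}
\label{eq:spread}
\max_Q\pi\le\tfrac14\pi(Q),\qquad \mu(\rho)\le p\,\pi(\rho^\pm),\quad\text{where } p=8/\Lambda_m .
\end{equation}

We use three self-adjoint Markov operators on $L^2(\pi)$. The operator $E$ averages over cliques. The operator $P$ follows a run chosen according to $\mu$, conditioned on its first point. The operator $J$ makes an $A$-move, with transition probabilities satisfying
\[ J(v,v)=0,\qquad J(v,v')\ge\frac{\pi(v')}{2\pi(Q)}\quad (v\ne v'\text{ in }Q). \]
To construct $J$, first give each ordered pair $v\ne v'$ in $Q$ the mass $\pi(v)\pi(v')/(2\pi(Q))$. The mass left over at $v$ lies between $\pi(v)/2$ and $\pi(v)$. By \eqref{eq:spread} it is at most half of the total left over in $Q$. Arrange these masses as arcs of a circle and match antipodal points.

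\begin{lemma}
\label{lem:mix}
If $\|h\|\le1$ and $f=(JP)^nh$, then
\[ \|f-Ef\|,\qquad \|Pf-EPf\|,\qquad \|f(\rho^+)-Pf(\rho^-)\|_{L^2(\mu)} \]
are $O(n^{-1/4})$, with an absolute constant.
\end{lemma}

\begin{proof}
For any $y\in L^2(\pi)$ we have
\begin{align*}
\|P^2y-y\|^2&\le\|y\|^2-\|Py\|^2=\|y(\rho^+)-Py(\rho^-)\|^2_{L^2(\mu)},\\
\tfrac14\|Jy-y\|^2&\le\|y-Ey\|^2\le8\big(\|y\|^2-\|Jy\|^2\big).
\end{align*}
The first line is the spectral theorem and the formula for conditional variance. The second uses $JE=EJ=E$ and, on each clique,
\[ \|y\|^2-\|Jy\|^2=\tfrac12\sum_{u,v,v'}\pi(u)J(u,v)J(u,v')\big(y(v)-y(v')\big)^2, \]
where the points $u\ne v,v'$ carry at least half of the mass.

Put $y_i=(JP)^ih$ and $\Delta_i=\|y_i\|^2-\|y_{i+2}\|^2$. Comparing $y_{i+2}$ successively with $PJPy_i$, $P^2y_i$ and $y_i$ gives $\|y_{i+2}-y_i\|\le13\sqrt{\Delta_i}$. The left side is non-increasing in $i$, and $\sum_i\Delta_i\le2$, so it is $O(i^{-1/2})$. Hence $\Delta_i\le2\|y_{i+2}-y_i\|=O(i^{-1/2})$. The two displayed lines now bound the second and third quantities. The first is at most $\|Py_{n-1}-EPy_{n-1}\|$.
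\end{proof}

From now on $n=n_{m+1}$ and $\varepsilon=2^{-m-2}$. We write $o(1)$ for quantities that tend to zero as $n\to\infty$, at a rate computable from $r_0,\dots,r_m$ alone. In particular the rate does not depend on $C$, $N$ or $\tau$.

Let $c_1(v)\pi(v)$ be the contribution of the runs ending at $v$ to the first sum in \eqref{eq:cost}, and let $c_2(v)=32\max_Q\pi/\pi(Q)$ for $v\in Q$. Then $0\le c_1\le\omega(W_m)$ and $0\le c_2\le32$. Define
\[ u=(PJ)^{n-1}(c_1+Pc_2),\qquad \psi(t)=\tfrac15\max(\kappa+\varepsilon-t,0),\qquad \varphi=\psi(Eu). \]
Since $u\ge0$ and $\int u\,d\pi\le\kappa$, we have $0\le\varphi\le1$ and $\int\varphi\,d\pi\ge\varepsilon/5$. We will look for crossings in $U=\{\varphi>0\}$, which is a union of cliques.

\begin{lemma}
\label{lem:restrict}
If $n$ is large, the measure $\mu'=\varphi(\rho^-)\mu$ satisfies $\cost(\mu')\le10|\mu'|$.
\end{lemma}

\begin{proof}
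Write $u=Pf'$ with $f'=(JP)^{n-2}J(c_1+Pc_2)$, and put $\varphi'=\psi(Ef')$. By Lemma~\ref{lem:mix}, $\varphi(\rho^-)-\varphi'(\rho^+)$ is $o(1)$ in $L^1(\mu)$. So the symmetric measure
\[ \mu_1=\tfrac12\big(\varphi(\rho^-)+\varphi(\rho^+)\big)\mu \]
is within $o(1)$ of $\chi(\rho^+)\mu$, where $\chi=(\varphi+\varphi')/2$ is constant on cliques. By \eqref{eq:additive},
\[ \cost(\mu_1)+\cost(\mu-\mu_1)\le\kappa+o(1). \]
By optimality, $\cost(\mu-\mu_1)\ge\kappa(1-|\mu_1|)$. As $|\mu_1|=|\mu'|\ge\varepsilon/5$, we obtain $\cost(\mu_1)\le\kappa|\mu_1|+o(1)\le5|\mu'|$ for large $n$. Finally $\mu'\le2\mu_1$.
\end{proof}

\subsection{Finding crossings}

For a crossing $\gamma$ put $\lambda(\gamma)=\min(\pi(\gamma^-),\pi(\gamma^+))$.

\begin{lemma}
\label{lem:cross}
If $n$ is large, there is a crossing system $X_{m+1}$ with all endpoints in $U$ and
\[ \sum_{\gamma\in X_{m+1}}\lambda(\gamma)\ge\tfrac14q^{-L-2}|\mu'|. \]
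\end{lemma}

\begin{proof}
Go through the $(m+1)$-crossings of length at most $\ell_{m+1}$ with endpoints in $U$, in order of decreasing $\lambda$. Select a crossing and its reverse whenever neither of its two end cliques has been used. Suppose that the resulting system violates the inequality.

Consider the pairs $(\rho,\theta)$ with $0<\theta<\mu'(\rho)$. Their total measure is $|\mu'|$. Call such a pair \emph{spoiled} if a selected crossing $\gamma$ with $2q\lambda(\gamma)\ge\theta$ starts in the clique of $\rho^-$. At most $q^{L+1}$ runs start in a clique, so the spoiled pairs have measure less than $|\mu'|/2$.

For a point $v$ and $\theta>0$, merge the common suffixes of the runs with $\rho^+=v$ and $\mu'(\rho)>\theta$. This gives a tree rooted at $v$, whose leaves are these runs. If it is nonempty, let its weight be $\Lambda_m$ plus the sum of $\omega$ over its steps. Summed over $v$ and integrated over $\theta$, these weights give the first two terms of $\cost(\mu')$, which total at most $10|\mu'|$. Hence for some $v$ and $\theta$ the tree has $t\ge1$ unspoiled leaves and weight at most $20t$. In particular
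\[ t\ge\Lambda_m/20\ge8|R_{m+1}|. \]

Expand every step into its moves, and make a depth-first tour of the tree from $v$. The tour has at most $40t$ moves, of which at most $t/10$ are $A$-moves. Mark the visits to the unspoiled leaves. Their tokens are distinct by \eqref{eq:distinct}. Since $v\tau$ is not bad, two marked leaves have the same $(m+1)$-slot and different colours, with no $A$-move at that slot between them on the tour. The tree geodesic between these leaves also has no such move, and its length is at most $2\omega(W_m)$.

The cliques of the two leaves lie in $U$ and have $\pi$-mass greater than $\theta$. By \eqref{eq:spread}, each contains another point of mass at least $\theta/(2q)$. Extend the geodesic to these two points by $A$-moves. The result is an $(m+1)$-crossing $\gamma$ of length at most $\ell_{m+1}$ with $2q\lambda(\gamma)\ge\theta$. Either $\gamma$ was selected, or it shares an end clique with a crossing selected earlier. In both cases one of the two leaves is spoiled, a contradiction.
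\end{proof}

\subsection{The next measure}

Choose $\gamma\in X_{m+1}$ with probability proportional to $\lambda(\gamma)$. From each endpoint of $\gamma$, independently, follow $P,J,P,\dots,J,P$, with $n$ occurrences of $P$. Reverse the path leaving $\gamma^-$ and concatenate the three pieces. This produces a run of $W_{m+1}$, and its law $\nu$ is symmetric. We estimate $\cost(\nu)$.

Each endpoint of $\gamma$ has law $g\pi$, where $g$ is supported in $U$ and $0\le g\le20q^{L+2}/\varepsilon$ by Lemma~\ref{lem:cross}. Put $f=(JP)^{n-1}g$. The initial run of $W_m$ ends at a point with law $f\pi$. Given everything after it, this run has law $\mu$ conditioned on its last point. So the terms of $\cost(\nu)$ with $k<L$ add up to $\langle f,c_1\rangle$.

We have $\nu^+=(Pf)\pi$. The last term of $\cost(\nu)$ is therefore at most
\[ \langle EPf,c_2\rangle+32\|Pf-EPf\|=\langle Pf,c_2\rangle+o(1). \]
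By Lemma~\ref{lem:mix} and the definition of $U$,
\[ \langle f,c_1\rangle+\langle Pf,c_2\rangle=\langle g,u\rangle=\langle g,Eu\rangle+o(1)\le\kappa+\varepsilon+o(1). \]

For $i\le n$, condition on everything after the first $i$ runs of $W_m$. By \eqref{eq:spread}, any particular choice of the preceding steps has probability at most $p^i$. Thus $M_k(\nu)\le p^i$ from that position on, and the remaining terms of $\cost(\nu)$ total at most
\[ \big(\omega(W_m)+400\big)\sum_{i\ge1}p^i+\big(\omega(W_{m+1})+\Lambda_{m+1}\big)p^n\le2^{-m-6}+o(1). \]
Here we used that $\omega(W_{m+1})$ and $\Lambda_{m+1}$ grow linearly in $n$, because $R_{m+2}=T(W_m)$ does not depend on $n$.

Altogether $\cost(\nu)\le\kappa+2^{-m-2}+2^{-m-6}+o(1)$. This is at most $4-2^{-m-1}$ once $r_{m+1}$ exceeds a bound computable from $r_0,\dots,r_m$. We fix the sequence $(r_m)$ accordingly. This proves $(*)_{m+1}$, and with it Proposition~\ref{prop:large} and Theorem~\ref{thm:criterion}. \qed

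\section{The construction in the plane}
\label{sec:plane}

\begin{proposition}
\label{prop:plane}
There are an alphabet $\Sigma_0$ and a homomorphism $F\to\Aut(\Sigma_0^{\Z^2})$ whose image does not have property A.
\end{proposition}

We draw the words $W_m$ along Hilbert curves and let heads execute them. Condition (b) has to hold in every configuration, including those with tiling errors and many heads.

\subsection{The static layers}

Think of the cells of $\Z^2$ as unit squares. The Hilbert curve of order $r$ visits the cells of a $2^r\times2^r$ square. It fills each dyadic subsquare by a smaller Hilbert curve, running from a corner to an adjacent corner. Its middle step joins two cells that touch the centre.

Label the steps of a curve of order $r_m$ by $W_m$. Each step $\ix_i$ is followed by $W_{i-2}$, which fills a subsquare of order $r_{i-2}$. We call this subsquare the \emph{zone} of the step. It has a corner at the centre of a subsquare of order $r_i$. The curve enters the zone through one unit edge and leaves through another. Of the two remaining arcs of its boundary, the one to the left of the curve is the \emph{wire} of the zone, directed from the entry to the exit.

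Different zones have disjoint boundaries. Indeed, a zone of $\ix_{i'}$ lies in the interior of its own subsquare of order $r_{i'}$, so it misses the boundary of a zone of $\ix_i$ when $i'\le i-2$. If $i'=i-1$, one zone is at a corner of a subsquare of order $r_{i-1}$, the other is at the centre of such a subsquare, and they are too small to meet.

Give each cell a label recording its entry and exit sides, the instruction of its outgoing step (without the index of $\ix$), which of its sides lie on the wire of a zone containing it, and whether it is the last cell of a zone.

These labels are generated by substitutions. The \emph{type} of a subsquare of order $k$ records
\begin{itemize}
\item where the curve enters and leaves it, and the outgoing instruction,
\item which of its four sides carry the wire of a zone containing it, and whether its last cell ends such a zone,
\item whether its incoming step is an $\ix_i$ with $r_{i-2}<k<r_i$, and if so, which of the at most two possible values $i$ takes.
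\end{itemize}
There are finitely many types. The types of the four quadrants are determined by the type of the square, by whether $k=1$, and by whether $k$ and $k-1$ belong to $\{r_i\}$. (We ignore entries that are meaningless for a given $k$.) This gives a computable sequence $\zeta_1,\zeta_2,\dots$ from a finite set of $2\times2$ substitutions. A \emph{block of order $k$} is the image of a type under $\zeta_1\circ\dots\circ\zeta_k$. In a block of order $r_m$, $m\ge1$, the middle step and its zone are labelled as described above, whatever the type.

We use two known results.
\begin{itemize}
\item \emph{Aubrun and Sablik} \cite{AS14}. For a computable sequence from a finite set of $2\times2$ substitutions, the configurations all of whose finite patterns occur in blocks form a sofic shift. Fix a shift of finite type that maps onto ours symbol by symbol.
\item \emph{Kari} \cite[Lemma 5]{Ka94}, see also \cite[Section 4]{Me08}.\footnote{In the original tile set the curve visits a copy of $2\Z\times2\Z$. Grouping the tiles into $2\times2$ squares gives the form stated here.} There is a finite set of tiles, each pointing to a neighbouring cell, with a local validity condition having two properties. In some everywhere valid configuration the directions trace Hilbert curves of arbitrarily large order. In any configuration, every sufficiently long path that follows the directions and is valid at each of its cells covers a square of any prescribed size.
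\end{itemize}
Each cell carries a symbol of the shift of finite type, a Kari tile, and possibly a \emph{stop mark}. These data never change. A cell is \emph{usable} if both layers are locally valid there, it has no stop mark, and its exit side agrees with the direction of its Kari tile.

\subsection{The heads}

The dynamic data are kept at the corners of cells, which we call \emph{vertices}. Formally, a vertex is stored in the cell to its north-east. Each vertex carries a bit, a stack of at most eight records from a finite set, and one of the following: a head, an arrow to an adjacent vertex, or nothing. A head remembers a current cell among the four adjacent ones, the factor of the last letter it read, and whether it is \emph{locked}. This completes the description of $\Sigma_0$.

A head can read a letter $s$ only if its current cell is usable and $s$ does not belong to the remembered factor. If the head is locked and $s$ is an $A$-letter, the head stays where it is, becomes unlocked, and sets the bit at its vertex to $0$.

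In all other cases $s$ must match the instruction of the cell: $s\in B_i$ for $\ib_i$, and $s$ an $A$-letter for $\ia$ or $\ix$. The head must stand at the left endpoint of the entry side. It walks clockwise around the cell to the left endpoint of the exit side, and the next cell becomes current. The following rules apply.
\begin{enumerate}
\item The head may walk from a vertex $y$ to $y'$ only if the arrow at $y'$ points to $y$. It leaves at $y$ an arrow pointing to $y'$.
\item When it walks along an edge marked as a wire in the label of the cell, it copies the bit at the initial vertex to the terminal vertex.
\item It may leave the last cell of a zone only if the bit at the vertex it reaches is $0$.
\item After an instruction $\ix$ it is locked, and sets the bit at its new vertex to $1$. After any other instruction it is unlocked.
\end{enumerate}
In either case the head then remembers the factor of $s$, and pushes onto the stack at its new vertex a record of $s$, its walk, and all the data it has overwritten. If any requirement fails, or the stack is full, the letter cannot be read.

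Let $Z$ be the set of configurations with a distinguished head, and let $z_s$ be the result of that head reading $s$. Thanks to the records, $Z$ is a forest. Whether $z$ is a child can be decided locally, by undoing the top record and reading the letter again. Thus every letter acts on $Z$ by a local rule.

The \emph{territory} of a head is the set of vertices from which the arrows lead to it. Territories are disjoint, and by the first rule they are unchanged when any head moves. A head modifies only its own territory. Its behaviour depends only on its territory and the static layers, because a vertex outside the territory never points into it.

We may therefore let a letter act on all heads simultaneously. This defines a homomorphism $F\to\Aut(\Sigma_0^{\Z^2})$ with the same kernel as the action on $Z$. It remains to check the hypotheses of Theorem~\ref{thm:criterion}.

\begin{proof}[Proof of Proposition~\ref{prop:plane}]
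Consider a head following a correctly labelled Hilbert curve through a square. It walks along edges that the curve does not cross. These edges contain no cycle, since a cycle would enclose a cell that the curve could not reach. So the head walks on a tree.

In particular, while traversing a zone it walks the edges of the wire in order, and carries the bit from the first vertex of the wire to the last. Other zones do not disturb this bit, since the wires are disjoint. After a step $\ix_i$ the head has two options. If it reads an $A$-letter of a new colour, the bit becomes $0$ and it can later leave the zone. If it reads a $B$-letter, the bit remains $1$, and it can execute $W_{i-2}$ but nothing more. This is exactly the recursion defining $T(\ix_iW)$.

For (a), take everywhere valid static layers that agree on a block of order $r_m$ whose type has no wire, no zone end and no pending zone. This is possible because such blocks occur arbitrarily deep inside large labelled Hilbert curves. Put a stop mark on the last cell only. Place an unlocked head at the start, remembering the factor $A_1$. Empty all stacks, and direct the arrows along the tree towards the head. A vertex receives at most two records for each of its four edges, so the stacks never overflow. The orbit of this point is $T(W_m)$.

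For (b), take a very long descending path. At least every second step advances the head to the next cell, so the head follows a long path of usable cells. By Kari's result these cells cover a large square. The finite type rules hold throughout this square, so by compactness its central part is a pattern of the sofic shift. It thus contains three disjoint blocks of order $r_m$.

In one of them, the zone of the middle step contains neither the first nor the last cell of the path. So the head enters this zone by the step $\ix_m$, reaching a point $y\in Z$, then traverses the zone and leaves it. By the third rule, the letter it reads at $y$ is an $A$-letter.

Suppose that the head reads a $B$-letter at $y$ instead. It then follows the same cells and edges, and pushes no more records at any vertex. So all tests on usability, arrows and stacks succeed, as they did on the given path. Hence $y$, its $B$-children and their descendants form a copy of $T(W_{m-2})=R_m$. The path passes the $m$-gate $y$.
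\end{proof}

\section{Embedding results}
\label{sec:embed}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the classical marker method. Assume $0,1\in\Sigma$. Consider binary $k\times k$ patterns whose top row is $1^k$, whose second row is $01^{k-2}0$, and whose other rows begin and end with $0$. Call the remaining cells \emph{data cells}. Two occurrences of such patterns at different heights cannot overlap, because of the top row of the lower one. Two occurrences at the same height can share only an outer column, because of the second row. So no occurrence contains a data cell of another.

For large $k$, code the symbols of $\Sigma_0$ by distinct patterns of this form. Replacing code patterns by code patterns neither creates nor destroys occurrences. On each coset of $k\Z^2$, a configuration over $\Sigma$ thus codes a configuration over $\Sigma_0$. Where there is no code pattern, we read a fixed symbol with neither a head nor an arrow. Our automata never change such a symbol. Applying them on all cosets embeds the group of Proposition~\ref{prop:plane} in $\Aut(\Sigma^{\Z^2})$.

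Finally, if $\Z^2\le G$, then acting on each left coset of $\Z^2$ separately embeds $\Aut(\Sigma^{\Z^2})$ in $\Aut(\Sigma^G)$, as in \cite{Sa17}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS14} N. Aubrun and M. Sablik. Multidimensional effective S-adic subshifts are sofic. \emph{Unif. Distrib. Theory} 9, 2014. arXiv:1103.0895.

\bibitem{BKS16} S. Barbieri, J. Kari and V. Salo. The group of reversible Turing machines. In \emph{AUTOMATA 2016}, Springer, 2016.

\bibitem{Be73} C. H. Bennett. Logical reversibility of computation. \emph{IBM J. Res. Develop.} 17, 1973.

\bibitem{BLR88} M. Boyle, D. Lind and D. Rudolph. The automorphism group of a shift of finite type. \emph{Trans. Amer. Math. Soc.} 306, 1988.

\bibitem{BNSWW13} J. Brodzki, G. Niblo, J. \v{S}pakula, R. Willett and N. Wright. Uniform local amenability. \emph{J. Noncommut. Geom.} 7, 2013.

\bibitem{CS24} A. Callard and V. Salo. Distortion element in the automorphism group of a full shift. arXiv:2208.00685.

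\bibitem{Gr03} M. Gromov. Random walk in random groups. \emph{Geom. Funct. Anal.} 13, 2003.

\bibitem{GHW05} E. Guentner, N. Higson and S. Weinberger. The Novikov conjecture for linear groups. \emph{Publ. Math. IH\'ES} 101, 2005.

\bibitem{GK02} E. Guentner and J. Kaminker. Exactness and the Novikov conjecture. \emph{Topology} 41, 2002.

\bibitem{HR00} N. Higson and J. Roe. Amenable group actions and the Novikov conjecture. \emph{J. Reine Angew. Math.} 519, 2000.

\bibitem{Ho10} M. Hochman. On the automorphism groups of multidimensional shifts of finite type. \emph{Ergodic Theory Dynam. Systems} 30, 2010.

\bibitem{Ka94} J. Kari. Reversibility and surjectivity problems of cellular automata. \emph{J. Comput. System Sci.} 48, 1994.

\bibitem{KR90} K. H. Kim and F. W. Roush. On the automorphism groups of subshifts. \emph{Pure Math. Appl. Ser. B} 1, 1990.

\bibitem{Me08} T. Meyerovitch. Finite entropy for multidimensional cellular automata. \emph{Ergodic Theory Dynam. Systems} 28, 2008. arXiv:math/0703167.

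\bibitem{Os18} D. Osajda. Residually finite non-exact groups. \emph{Geom. Funct. Anal.} 28, 2018.

\bibitem{Os20} D. Osajda. Small cancellation labellings of some infinite graphs and applications. \emph{Acta Math.} 225, 2020.

\bibitem{Oz00} N. Ozawa. Amenable actions and exactness for discrete groups. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 330, 2000.

\bibitem{Sa17} V. Salo. No Tits alternative for cellular automata. arXiv:1709.00858.

\bibitem{Sa18} V. Salo. Universal groups of cellular automata. arXiv:1808.08697.

\bibitem{Sa25} V. Salo. Word problems and embedding-obstructions in cellular automata groups on groups. arXiv:2503.05572.

\bibitem{Wi06} R. Willett. Some notes on property A. arXiv:math/0612492.

\bibitem{Yu00} G. Yu. The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space. \emph{Invent. Math.} 139, 2000.

\end{thebibliography}

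\end{document}
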